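# Ergodicity of non-abelian monodromy and the Katzarkov–Pantev–Simpson conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the monodromy group of every non-isotrivial algebraic family of curves of genus at least two acts ergodically on each component of the character variety of every compact connected semisimple group. This proves the density conjecture of Katzarkov, Pantev and Simpson for all semisimple groups, and determines exactly when it holds for reductive groups. We also prove that the lifted Teichmüller flow of Forni and Goldman is mixing over every ergodic $SL_2(\mathbb R)$-invariant probability measure. The proofs attach a bounded strictly plurisubharmonic function on Teichmüller space to each non-constant $L^2$ function on the character variety.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\pi$, mapping class group $\mathrm{Mod}$ and Teichmüller space $\mathcal T$. For a compact connected Lie group $K$ with complexification $G$, put
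$$X_K=\mathrm{Hom}(\pi,K)/K,\qquad X_G=\mathrm{Hom}(\pi,G)/\!/G .$$
The group $\mathrm{Mod}$ preserves each component of $X_K$ and its finite symplectic measure.

A *family of curves* means a smooth projective morphism $\mathcal C\to B$ with connected fibres of genus $g$, where $B$ is a smooth connected quasi-projective complex variety. Its *monodromy group* $\Gamma$ is the image of $\pi_1(B)$ in $\mathrm{Mod}$.

Katzarkov, Pantev and Simpson conjectured that whenever $\Gamma$ is infinite, it has a Zariski dense orbit on $X_{GL_n}$ [KPS, Conjecture 4.2]. Banerjee [Ba] states the conjecture for all non-isotrivial families and reductive groups. He observes that a positive-dimensional abelianization of $G$ can obstruct it, and describes the case of arbitrary families as wide open.

### Previous results

- The full group $\mathrm{Mod}$ is ergodic on the components of $X_K$, by Goldman [Go] for $SU(2)$ and Pickrell–Xia [PX] in general. Ergodicity is also known for the Johnson kernel when $K=SU(2)$ [FM], and for the Torelli group when $K$ is semisimple [Bo].
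- For $GL_n$ with $n$ odd, [KPS] proves Zariski density in two cases. One is when the genus is large and $\Gamma$ virtually contains a hyperelliptic mapping class group. The other is for Lefschetz pencils of high degree on surfaces with $b_1=0$.
- For semisimple groups, [Ba] proves Zariski density and ergodicity for Lefschetz pencils in $|kD|$, with $D$ very ample and $k\ge7$.
- Forni and Goldman [FG] lift the Teichmüller flow to the flat bundle with fibre a component of $X_K$. They prove mixing over the Masur–Veech measure of the top stratum, and ask about other invariant measures. The case of disconnected strata is recorded as open in [FGLM].

### New results

**Theorem A.** *Let $\Gamma$ be the monodromy group of a non-isotrivial family of curves, and let $K$ be compact, connected and semisimple. Then the action of $\Gamma$ on each component of $X_K$ is ergodic, and in fact weakly mixing.*

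This applies, for example, to all Kodaira fibrations, all Teichmüller curves, and all non-isotrivial pencils of genus at least two.

**Theorem B.** *Let $\Gamma$ be as in Theorem A, and let $G$ be a connected complex reductive group with maximal compact subgroup $K$.*

1. *Suppose that $G$ is semisimple, or that no non-zero class in $H_1(\Sigma,\mathbb Z)$ has a finite $\Gamma$-orbit. Then $\Gamma$ is ergodic on each component of $X_K$. Each irreducible component of $X_G$ contains an orbit lying in no proper closed analytic subset of that component. In particular this orbit is Zariski dense, and invariant meromorphic functions on the component are constant.*
2. *In all other cases, each irreducible component of $X_G$ carries a non-constant invariant regular function.*

So the abelian obstruction is the only obstruction to the conjecture.

Let $\mathcal Q\to\mathcal T$ be the bundle of unit-area holomorphic quadratic differentials, with its usual $SL_2(\mathbb R)$-action.

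**Theorem C.** *Let $K$ be compact, connected and semisimple, and let $X$ be a component of $X_K$. Let $\nu$ be any ergodic $SL_2(\mathbb R)$-invariant probability measure on $\mathcal Q/\mathrm{Mod}$. Give $(\mathcal Q\times X)/\mathrm{Mod}$ the local product of $\nu$ and the normalized symplectic measure. Then $SL_2(\mathbb R)$ acts ergodically on this space, and the lifted Teichmüller geodesic and horocycle flows are mixing.*

Passing to conjugacy classes matters in Theorem A. Saadi [Sa] found a lattice Veech group in genus two that is not ergodic on $\mathrm{Hom}(\pi,SU(2))$, but his invariant function does not descend to $X_{SU(2)}$.

### Method

From now on $K$ is semisimple, except in the proof of Theorem B. Fix a component of $X_K$, and let $M$ be its open subset of representations whose centralizer is the centre of $K$. Each $t\in\mathcal T$ gives $M$ a Kähler metric $|\cdot|_t$, and the Kähler form does not depend on $t$. For real $f\in L^2(M)$ define
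$$\Phi_f(t)=\inf_{v\in C_c^\infty(M,\mathbb R)}\ \int_M\Big((v-f)^2+\tfrac12|dv|_t^2\Big).$$
Clearly $0\le\Phi_f\le\|f\|^2$, and $\Phi_{\gamma f}(\gamma t)=\Phi_f(t)$ for $\gamma\in\mathrm{Mod}$. Theorems A–C follow from the next result.

**Theorem D.** *The function $\Phi_f$ is real analytic and plurisubharmonic on $\mathcal T$. It is strictly plurisubharmonic at every point unless $f$ is almost everywhere constant.*

Strictness comes from a theorem about a single curve $C$. View $M$ as a moduli space of holomorphic $G$-bundles $E$ on $C$, and write $K_C$ for the canonical bundle. Cup product with a class $\kappa\in H^1(C,T_C)$ gives a symmetric holomorphic bundle map
$$\kappa:\ T_E^*M=H^0(\operatorname{ad}E\otimes K_C)\longrightarrow H^1(\operatorname{ad}E)=T_EM .$$
Its rank can be at most $\dim G$, whereas $\dim_{\mathbb C}M=(g-1)\dim G$.

**Theorem E.** *If $\kappa\ne0$, then the local holomorphic vector fields in the image of $\kappa$, together with their iterated Lie brackets, span $TM$ outside a proper analytic subset.*

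The overall strategy is that of Griffiths' theorem of the fixed part [Gr]. The second variation in §3 is modelled on Toledo's plurisubharmonicity of energy [To] and on Forni's formulas for the Hodge norm [Fo]. The tensor $\kappa$ is the one used in Hitchin's connection [H2].

## 2. Standard facts

Let $\mathfrak k\subset\mathfrak g$ be the Lie algebras of $K\subset G$, and let $\langle\ ,\ \rangle$ be minus the Killing form. We use the following known results.

**(F1) The moduli space** [Ra, AB, Fa]. A complex structure $C$ on $\Sigma$ identifies our component of $X_K$ with an irreducible projective variety, the moduli space of semistable $G$-bundles of one topological type. The subset $M$ is the non-empty Zariski open set of stable bundles whose automorphism group is the centre of $G$. Thus $M$ is a connected complex manifold, dense and of full measure in the component. Locally on $M$ there is a universal bundle. For $E\in M$, the bundle $\operatorname{ad}E$ is semistable of degree zero, and $H^0(\operatorname{ad}E)=0$.

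**(F2) Hodge theory** [Gr, H2]. The real tangent space at $[\rho]\in M$ is $H^1(\Sigma,\mathfrak k_\rho)$. We identify it with the cotangent space using the symplectic form $\omega(\alpha,\beta)=\int_\Sigma\langle\alpha\wedge\beta\rangle$. Each $t\in\mathcal T$ gives a decomposition
$$H^1(\Sigma,\mathfrak g_\rho)=H_t^{1,0}\oplus H_t^{0,1},\qquad H_t^{1,0}=H^0(C_t,\operatorname{ad}E\otimes K_{C_t}).$$
This is the decomposition of covectors on $M$ into types. The Hermitian form $i\omega(\alpha,\bar\beta)$ is positive on the first summand and negative on the second. Changing its sign on the second gives $|\cdot|_t^2$.

The subspace $H_t^{1,0}$ varies holomorphically with $t$. Its derivative in a direction $\kappa\in T_t\mathcal T=H^1(C_t,T_{C_t})$ is cup product with $\kappa$, up to an immaterial sign convention.

**(F3) The cotangent bundle** [H1, BR]. A point of the holomorphic cotangent bundle $T^*M$ is a pair $(E,\theta)$ with $\theta\in H^0(\operatorname{ad}E\otimes K_C)$. A tangent vector there is represented by a variation
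$$(a,b)\in A^{0,1}(\operatorname{ad}E)\oplus A^{1,0}(\operatorname{ad}E),\qquad \bar\partial b+[a\wedge\theta]=0,$$
of $(\bar\partial,\theta)$, modulo the gauge variations $(\bar\partial\eta,[\theta,\eta])$. Up to a constant, the canonical symplectic form is
$$\Omega\big((a,b),(a',b')\big)=\int_C\langle a\wedge b'\rangle-\langle a'\wedge b\rangle .$$

**(F4) The Hitchin map.** Evaluating generators of $\mathbb C[\mathfrak g]^G$, of degrees $d_i$, on $\theta$ gives a map $h:T^*M\to\bigoplus_i H^0(K_C^{d_i})$. Its components Poisson commute [H1]. The nilpotent cone $h^{-1}(0)$ has dimension $\dim M$ [La, Fa, Gi]. Projectivizing the cone shows that bundles outside a proper analytic subset of $M$ are *very stable*: they admit no non-zero nilpotent $\theta$.

**(F5) Components** [Li]. The topological type in $\pi_1(G)=\pi_1(K)$ indexes both the connected components of $\mathrm{Hom}(\pi,K)$ and the irreducible components of $\mathrm{Hom}(\pi,G)$.

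## 3. Theorem E implies Theorem D

Take a coordinate ball $\{|t|<1\}$ in $\mathcal T$, centred at an arbitrary point. In this section, $\partial$, $\bar\partial$ and unlabelled norms refer to the Kähler structure of $M$ at $t=0$.

### The variation of the metric

At each point of $M$, the space $H_t^{1,0}$ is the graph of a map $Z_t:H_0^{1,0}\to H_0^{0,1}$ of norm less than one, holomorphic in $t$. The Schwarz lemma gives $\|Z_t\|\le|t|$. By the Cauchy estimates, the power series of $Z_t$ converges for small $t$ **uniformly on $M$**. For this reason the non-compactness of $M$ causes no difficulty.

In an orthonormal basis of $H_0^{1,0}$ and its conjugate, $Z=Z_t$ is a symmetric matrix. Write a real covector as $\xi=(\alpha,\bar\alpha)$. Its component in $H_t^{1,0}$ is $(a,Za)$, where $\alpha=a+\bar Z\bar a$. Hence $(1-\bar ZZ)a=\alpha-\bar Z\bar\alpha$, and
$$
\begin{aligned}
\tfrac12|\xi|_t^2=|a|^2-|Za|^2
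&=(\alpha-\bar Z\bar\alpha)^*(1-\bar ZZ)^{-1}(\alpha-\bar Z\bar\alpha)\\
&=|\alpha|^2-2\operatorname{Re}(\alpha^TZ\alpha)+2|Z\alpha|^2+O(|t|^3|\alpha|^2).
\end{aligned}\tag{1}
$$

Let $W\subset L^2(M,\mathbb R)$ be the Sobolev closure of $C_c^\infty(M,\mathbb R)$ for the norm
$$\|v\|_W^2=\|v\|^2+\tfrac12\|dv\|^2.$$
By (1), the forms $\|v\|^2+\frac12\int|dv|_t^2$ are bounded and coercive on $W$, and depend real analytically on $t$ in operator norm. So the infimum defining $\Phi_f(t)$ is attained at a unique element of $W$, and $\Phi_f$ is real analytic. Let $u$ be the minimizer at $t=0$.

Put $n=\dim_{\mathbb C}M$. For complex-valued $v\in C_c^\infty(M)$, the form $(|\partial v|^2-|\bar\partial v|^2)\,\omega^n$ is a constant multiple of $dv\wedge d\bar v\wedge\omega^{n-1}$. By Stokes' theorem, $\|\partial v\|=\|\bar\partial v\|$. The Hilbert norm on the complexification $W_{\mathbb C}$ therefore satisfies
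$$\|v\|_W^2=\|v\|^2+\|\partial v\|^2.\tag{2}$$

### The Levi form

Restrict to a complex line through $0$ with tangent vector $\kappa\neq0$. Now $t$ is a scalar, and $Z_t=t\kappa+O(t^2)$. Define a bounded complex linear functional on $W_{\mathbb C}$ by
$$\ell(v)=\int_M(\partial v)^T\kappa\,\partial u .$$
By (1) and the minimality of $u$, the functional defining $\Phi_f(t)$ takes at $u+v$, for $v\in W$, the value
$$\Phi_f(0)+\|v\|_W^2-4\operatorname{Re}\big(t\ell(v)\big)-2\operatorname{Re}\int_M(\partial u)^TZ_t\,\partial u+2|t|^2\|\kappa\,\partial u\|^2,$$
up to an error $O(|t|^3+|t|^2\|v\|_W+|t|\|v\|_W^2)$. With or without the error, the minimum occurs at some $v=O(|t|)$. Hence
$$\Phi_f(t)-\Phi_f(0)=-4\|\operatorname{Re}(t\ell)\|_{W^*}^2-2\operatorname{Re}\int_M(\partial u)^TZ_t\,\partial u+2|t|^2\|\kappa\,\partial u\|^2+O(|t|^3).$$

Average over $|t|=r$. The second term on the right averages to zero, since $Z_t$ is holomorphic and $Z_0=0$. The first averages to $-2r^2\|\ell\|^2$, where $\|\ell\|$ is the norm of $\ell$ on $W_{\mathbb C}$. Thus
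$$\frac{\partial^2\Phi_f}{\partial t\,\partial\bar t}(0)=2\big(\|\kappa\,\partial u\|^2-\|\ell\|^2\big).\tag{3}$$

The norm of $\ell$ is attained at a unit vector $v\in W_{\mathbb C}$. Since $v\ne0$ in $L^2$, equation (2) gives $\|\partial v\|<1$. By Cauchy–Schwarz,
$$\|\ell\|=|\ell(v)|\le\|\partial v\|\,\|\kappa\,\partial u\|.$$
So (3) is non-negative, and it vanishes only if $\kappa\,\partial u=0$ almost everywhere.

Suppose that it vanishes. Since $\kappa$ is symmetric, every local holomorphic vector field in the image of $\kappa$ annihilates the distribution $u$. So do their iterated brackets. By Theorem E, $\partial u=0$ outside a proper analytic subset. The complement of this subset is connected and has full measure, and $u$ is real. Hence $u$ is almost everywhere constant.

The Euler–Lagrange equation for $u$ now says that $\int(u-f)v=0$ for all $v\in C_c^\infty(M)$. Thus $f=u$ is constant. ∎

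## 4. Theorem D implies Theorems A, B and C

**Proof of Theorem A.** The family gives a non-constant holomorphic map $\phi:\widetilde B\to\mathcal T$ from the universal cover of $B$, equivariant for the monodromy. Let $f\in L^2(M)$ be real and $\Gamma$-invariant. Then $\Phi_f\circ\phi$ descends to a bounded plurisubharmonic function on $B$.

Such a function extends plurisubharmonically to a smooth projective compactification of $B$, so it is constant. Since $d\phi\neq0$ somewhere, $\Phi_f$ is not strictly plurisubharmonic. By Theorem D, $f$ is constant. This proves ergodicity.

Applying this to $K\times K$ shows that the diagonal action on $M\times M$ is ergodic, which is weak mixing. ∎

**Proof of Theorem B.** Let $A$ be the identity component of the centre of $K$, and let $K'=[K,K]$. Since $H_1(\Sigma,\mathbb Z)$ is free, every homomorphism $\pi\to K/K'$ lifts to $A$. So multiplication
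$$\mathrm{Hom}(\pi,A)\times\mathrm{Hom}(\pi,K')\to\mathrm{Hom}(\pi,K)\tag{4}$$
is surjective, and likewise for the complexified groups. It exhibits $X_K$, equivariantly and compatibly with measure classes, as the quotient of $X_A\times X_{K'}$ by a finite group.

(1) By hypothesis, no non-trivial character of the torus $X_A$ has a finite $\Gamma$-orbit. By Fourier expansion, $\Gamma$ is ergodic on $X_A$. The product of an ergodic action and a weakly mixing action is ergodic. So Theorem A gives ergodicity on each component of $X_K$. The measure has full support, so almost every orbit is dense in its component.

Let $\rho:\pi\to K'$ have central centralizer. The variety $\mathrm{Hom}(\pi,K'_{\mathbb C})$ is smooth at $\rho$. Near $\rho$, the subset $\mathrm{Hom}(\pi,K')$ is a totally real submanifold of maximal dimension, because complex cocycles are the complexification of real cocycles. By (F5) and (4), each irreducible component of $\mathrm{Hom}(\pi,G)$ is therefore the smallest closed analytic set containing some component of $\mathrm{Hom}(\pi,K)$. The image in $X_G$ of a dense orbit in the corresponding component of $X_K$ has the required property.

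(2) Choose a non-trivial character $\chi:G\to\mathbb C^*$ and a finite orbit $S\subset H_1(\Sigma,\mathbb Z)\setminus\{0\}$. The regular function
$$\rho\longmapsto\sum_{\gamma\in S}\chi(\rho(\gamma))$$
is invariant. On each orbit of the torus $X_A$, it is a linear combination of distinct non-trivial characters with non-zero coefficients. Hence it is non-constant on each component. ∎

**Proof of Theorem C.** We may replace $X$ by $M$. Represent a bounded real invariant function by a Borel function $F$ on $\mathcal Q\times M$ that is strictly invariant under $SL_2(\mathbb R)\times\mathrm{Mod}$ [Zi, Appendix B]. Let $t(q)\in\mathcal T$ be the point below $q\in\mathcal Q$, and put
$$f_q=F(q,\cdot),\qquad\Psi(q)=\Phi_{f_q}(t(q)).$$
The function $\Psi$ is bounded, measurable and $\mathrm{Mod}$-invariant.

Let $a=\operatorname{diag}(2,1/2)$, and let $r_\vartheta$ be rotation by $\vartheta$. The function $f_q$ does not change along the $SL_2(\mathbb R)$-orbit of $q$. The points $t(ar_\vartheta q)$ run uniformly around a circle centred at $t(q)$ in the Teichmüller disc of $q$. This disc is holomorphically embedded, so Theorem D gives
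$$\frac1{2\pi}\int_0^{2\pi}\Psi(ar_\vartheta q)\,d\vartheta\ \ge\ \Psi(q),$$
with strict inequality unless $f_q$ is constant.

The two sides have the same $\nu$-integral. So $f_q$ is constant for almost every $q$, and the ergodicity of $\nu$ shows that $F$ is constant. Mixing follows from the Howe–Moore theorem [Zi, Chapter 2]. ∎

## 5. Reduction of Theorem E to Hitchin fibres

Fix $C$, and represent $\kappa$ by a Beltrami differential $\mu\in A^{0,1}(T_C)$. Consider the quadratic function
$$H(E,\theta)=\tfrac12\int_C\langle\mu\theta\wedge\theta\rangle$$
on $T^*M$. It is a linear combination of components of $h$, so it Poisson commutes with all of them.

**Proposition 5.1.** *Let $U\subset M$ be an open set of very stable bundles carrying a universal bundle. Let $\Lambda\subset T^*U$ be a non-empty connected, locally closed, coisotropic complex submanifold on which $h$ is a non-zero constant. If every point of $\Lambda$ is a critical point of $H:T^*M\to\mathbb C$, then $\kappa=0$.*

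**Proof of Theorem E, assuming Proposition 5.1.** Let $D_1$ be the image sheaf of $\kappa$, and put $D_{k+1}=D_k+[D_k,D_k]$. These sheaves are coherent. For some $k$, we have $D_k=D_{k+1}$ outside a proper analytic subset, and there it is an involutive subbundle. Suppose that its rank $r$ is less than $n=\dim M$.

Choose a small open set $U$ as in Proposition 5.1, with coordinates $y_1,\dots,y_n$ in which $D_k$ is spanned by $\partial_{y_1},\dots,\partial_{y_r}$. Let $p_1,\dots,p_n$ be the dual fibre coordinates, and put
$$I=(p_1,\dots,p_r)\subset R=\mathcal O(U)[p_1,\dots,p_n].$$
Then $\{I,I\}\subset I$. Since $\kappa$ is symmetric with image in $D_k$, we have $H\in I^2$, and hence $\{H,R\}\subset I$.

We claim that $\{h_j,I\}\subset I$ for each scalar component $h_j$ of $h$. The set
$$I'=\{\varphi\in I:\{h_j,\varphi\}\in I\}$$
is an ideal, and it is closed under Poisson brackets by the Jacobi identity. It contains every $\{H,y_i\}$, because
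$$\{h_j,\{H,y_i\}\}=\{H,\{h_j,y_i\}\}\in I.$$
Up to sign, $\{H,y_i\}$ is the vector field $\kappa(dy_i)$, regarded as a fibrewise linear function. Poisson brackets of such functions correspond to Lie brackets. For small $U$, these fields and their iterated brackets generate $I$. So $I'=I$, proving the claim.

Let $N=\{p_1=\dots=p_r=0\}\subset T^*U$. Choose a point of $N$, off the zero section, at which $h|_N$ has maximal rank. Let $\Lambda$ be a small connected piece of the fibre of $h|_N$ through this point.

The conormal bundle of $\Lambda$ is spanned by $dp_1,\dots,dp_r$ and the $dh_j$. All Poisson brackets among the functions $p_1,\dots,p_r,h_j$ vanish on $\Lambda$, so $\Lambda$ is coisotropic. Very stability gives $h|_\Lambda\neq0$. Finally, $dH=0$ at every point of $\Lambda$, since $H\in I^2$. Proposition 5.1 gives $\kappa=0$. ∎

## 6. Proof of Proposition 5.1

By (F3), the Hamiltonian vector field of $H$ is represented by $(\mu\theta,0)$. So at each point $(E,\theta)\in\Lambda$ there is a smooth section $s$ of $\operatorname{ad}E$ with
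$$\bar\partial s=\mu\theta,\qquad[\theta,s]=0.\tag{5}$$
The elliptic operator $\bar\partial$ is injective on sections of $\operatorname{ad}E$. Hence $s$ is unique and depends smoothly on the point of $\Lambda$.

The guiding case is $G=SL_2$ with $\theta$ nowhere zero. There $[\theta,s]=0$ forces $s=\theta(\beta)$ for a smooth vector field $\beta$ on $C$. Then $\mu=\bar\partial\beta$, so $\kappa=0$. We will reproduce this situation in a subquotient of $\operatorname{ad}E$ on a finite cover of $C$. We may shrink $\Lambda$ whenever convenient.

### 6.1. A parabolic reduction

Fix a Cartan subalgebra $\mathfrak t\subset\mathfrak g$. Normalizing an irreducible component of the cameral cover of $h(\Lambda)$ gives a finite map $\sigma:\widetilde C\to C$ from a smooth connected curve, together with a non-zero section
$$\tau\in H^0(\widetilde C,\mathfrak t\otimes\sigma^*K_C).$$
For every $(E,\theta)\in\Lambda$, the section $\tau$ is pointwise conjugate to the semisimple part of $\sigma^*\theta$. We regard $\sigma^*\theta$ as a section of $\sigma^*(\operatorname{ad}E\otimes K_C)$, and usually omit $\sigma^*$.

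On the complement $\widetilde C^\circ$ of a finite set, the centralizer of $\tau$ is a fixed Levi subalgebra $\mathfrak l$. Let $L$ be the corresponding connected group and $\mathfrak z$ the centre of $\mathfrak l$. Then $\tau$ takes values in $\mathfrak z$. Choose a parabolic subalgebra $\mathfrak l\oplus\mathfrak m$ with nilradical $\mathfrak m$. Since $\mathfrak g$ is semisimple and $\tau\neq0$, we have $\mathfrak m\ne0$.

For a nilpotent $e\in\mathfrak l$, choose an $\mathfrak{sl}_2$-triple $(e,e_0,e_-)$ in $\mathfrak l$, taken to be zero if $e=0$. Let $\mathfrak l=\bigoplus_j\mathfrak l_j$ be the grading by $\operatorname{ad}e_0$, and put
$$\mathfrak q=\mathfrak l_{\ge0}\oplus\mathfrak m,\qquad
\mathfrak n=\mathfrak l_{\ge1}\oplus\mathfrak m,\qquad
\mathfrak u=\mathfrak l_{\ge2}\oplus\mathfrak m .$$
Then $\mathfrak q$ is the Lie algebra of a parabolic subgroup $Q$, and $\mathfrak n$ is its nilradical. The ideal $\mathfrak m$ is orthogonal to $\mathfrak q$. For $\zeta\in\mathfrak z$, the affine space $\zeta+\mathfrak u$ is $Q$-stable.

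Suppose that $\zeta$ has centralizer $\mathfrak l$, and put $y=\zeta+e$. Then $\operatorname{ad}y$ is invertible on $\mathfrak m$. Jacobson–Morozov theory [CM, Chapter 3] gives $[\mathfrak l_{\ge0},e]=\mathfrak l_{\ge2}$, and shows that the stabilizer $G_y=L_e$ lies in $Q$. Consequently
$$[\mathfrak q,y]=\mathfrak u,\qquad\{Y\in\mathfrak g:[Y,y]\in\mathfrak u\}=\mathfrak q.\tag{6}$$

In particular, the $Q$-orbit of $y$ is open and dense in $\zeta+\mathfrak u$. Any $G$-conjugate of $y$ in $\zeta+\mathfrak u$ has a $Q$-orbit of dimension at least $\dim Q-\dim G_y=\dim\mathfrak u$, so it lies in this same orbit. All other elements of $\zeta+\mathfrak u$ lie in the boundary of the $G$-orbit of $y$. They are thus conjugate to elements $\zeta+e'$, with $e'\in\mathfrak l$ nilpotent and $\dim(L\cdot e')<\dim(L\cdot e)$.

Conditions such as "$\theta$ is conjugate to $\tau+e$" will be read in any local trivialization of $\sigma^*K_C$. The choice does not matter, because non-zero multiples of $e$ are $L$-conjugate to $e$.

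**Lemma 6.1.** *After shrinking $\Lambda$, there are a nilpotent $e\in\mathfrak l$ and a holomorphic $Q$-reduction of the universal bundle over $P=\Lambda\times\widetilde C$ in which $\theta$ takes values in $\tau+\mathfrak u$. Moreover, $\theta$ is $Q$-conjugate to $\tau+e$ on the complement $P^\circ$ of an analytic subset, and $P^\circ$ meets every curve $\{x\}\times\widetilde C$.*

*Proof.* Let $e$ run through representatives of the finitely many nilpotent orbits of $\mathfrak l$. The pointwise $Q$-reductions in which $\theta\in\tau+\mathfrak u$ form a closed analytic subset $Y_e$ of the associated $G/Q$-bundle over $P$. Its image $P_e\subset P$ is analytic, by properness.

The sets $P_e$ cover $\Lambda\times\widetilde C^\circ$, so at least one equals $P$. Among such $e$, choose one with $\dim(L\cdot e)$ minimal. Let $P^\circ$ be obtained from $\Lambda\times\widetilde C^\circ$ by removing all those $P_{e'}$ that differ from $P$.

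By minimality, $\theta$ is conjugate to $\tau+e$ on $P^\circ$. By the discussion above and the inclusion $G_y\subset Q$, the set $Y_e$ has exactly one point over each point of $P^\circ$. So a component of $Y_e$ maps properly and bimeromorphically to the manifold $P$. It defines a section that is holomorphic outside an analytic set of codimension at least two.

Since $\widetilde C$ is a compact curve, the image of that set in $\Lambda$ is a proper analytic subset. Shrink $\Lambda$ so that it avoids this image and lies in the projection of $P^\circ$. ∎

Fix this reduction. For a $Q$-module $V$, write $V_E$ for the associated vector bundle on $\widetilde C$. Put
$$\mathfrak s=\mathfrak z\oplus\mathfrak n.$$
This is an ideal of $\mathfrak q$, and $\theta$ takes values in $\mathfrak s_E$.

### 6.2. The section $s$ takes values in the same ideal

**Lemma 6.2.** *At every point $x=(E,\theta)$ of $\Lambda$, the section $\sigma^*s$ takes values in $\mathfrak s_E$.*

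*Proof.* Let $\mathfrak c\subset\operatorname{ad}E$ be the kernel sheaf of $\operatorname{ad}\theta$ on $C$. It is a holomorphic subbundle of Lie algebras, and $s$ is a smooth section of it. The endomorphism
$$\delta=\operatorname{ad}s|_{\mathfrak c}$$
is holomorphic, because $\bar\partial s=\mu\theta$ commutes with $\mathfrak c$.

*Step 1: $\delta$ induces zero on $H^1(C,\mathfrak c)$.* Let $a\in A^{0,1}(\mathfrak c)$. Then $(a,0)$ represents a tangent vector to $T^*M$.

By Lemma 6.1, at a general point of $C$ the adjoint orbit of $\theta$ stays constant as $x$ moves slightly in $\Lambda$. So if $(a',b')$ is tangent to $\Lambda$, then $b'$ lies generically in the image of $\operatorname{ad}\theta$, which is orthogonal to $\mathfrak c$. Therefore $\Omega((a,0),(a',b'))=0$. Since $\Lambda$ is coisotropic, $(a,0)$ is tangent to $\Lambda$.

Choose a path in $\Lambda$ with this tangent vector, and a gauge in which the derivative of $(\bar\partial,\theta)$ is exactly $(a,0)$. Differentiating (5) gives
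$$\bar\partial\dot s+[a,s]=0,\qquad[\theta,\dot s]=0.$$
Thus $\dot s$ is a smooth section of $\mathfrak c$, and $\delta a=\bar\partial\dot s$.

*Step 2: $\delta$ is nilpotent.* The characteristic polynomial of $\delta$ is constant, so $\mathfrak c$ splits into generalized eigenbundles. Let $\mathfrak c'$ be the sum of those with non-zero eigenvalue. Step 1 gives $H^1(\mathfrak c')=0$. Semistability of $\operatorname{ad}E$ gives $\deg\mathfrak c'\le0$. Since $g\ge2$, Riemann–Roch forces $\mathfrak c'=0$.

*Step 3: $\delta^2=0$.* Otherwise $\delta^k\ne0=\delta^{k+1}$ for some $k\ge2$. Choose a point $p\in C$, a coordinate $z$ at $p$, and $Y\in\mathfrak c_p$ with $\delta^kY\ne0$.

By Step 1, the principal part $\delta Y/z$ has zero class in $H^1(\mathfrak c)$. So it is the principal part of some $\psi\in H^0(\mathfrak c(p))$. The section $\varphi=\delta^{k-1}\psi$ is non-zero, since its principal part is $\delta^kY/z$. The section $\delta\varphi$ has no pole, so it vanishes because $H^0(\operatorname{ad}E)=0$.

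Thus $\varphi=[s,\delta^{k-2}\psi]$ commutes with $s$. By Jacobson's lemma, a matrix commutator $[A,B]$ that commutes with $A$ is nilpotent. Hence $\varphi$ is pointwise nilpotent. Multiplying it by a non-zero element of $H^0(K_C(-p))$ gives a non-zero nilpotent section of $\operatorname{ad}E\otimes K_C$. This contradicts very stability.

*Step 4.* At a general point of $\widetilde C$, choose a frame of the $Q$-reduction in which $\theta=\tau+e$. The fibre of $\mathfrak c$ there is the centralizer $\mathfrak l^e$, a graded subalgebra of $\mathfrak l_{\ge0}$.

Let $s_0$ be the degree-zero component of $s$. By Step 3, $(\operatorname{ad}s_0)^2=0$ on $\mathfrak l^e$. The element $s_0$ commutes with $e$ and $e_0$, hence with $e_-$. Since $\mathfrak l=\sum_j(\operatorname{ad}e_-)^j\mathfrak l^e$, we get $(\operatorname{ad}s_0)^2=0$ on $\mathfrak l$.

By Jacobson–Morozov, no non-zero element of a semisimple Lie algebra has this property. So $s_0\in\mathfrak z$, and $s\in\mathfrak s$ at our general point. By continuity this holds everywhere. ∎

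### 6.3. A quotient in which $\theta$ has no zeros

The algebra $\mathfrak z$ acts diagonalizably on the nilpotent algebra $\mathfrak n$, and non-trivially because $\mathfrak m\neq0$. It therefore has a non-zero weight $\alpha$ on $\mathfrak n/[\mathfrak n,\mathfrak n]$. Write $\mathfrak n_\lambda$ for the weight spaces of $\mathfrak z$, and put
$$\mathfrak i=\ker\alpha\ \oplus\ \Big([\mathfrak n,\mathfrak n]+\sum_{\lambda\ne\alpha}\mathfrak n_\lambda\Big),\qquad\mathfrak a=\mathfrak s/\mathfrak i .$$
The subspace $\mathfrak i$ is an ideal of $\mathfrak q=\mathfrak l_0\oplus\mathfrak n$. Indeed, $\mathfrak l_0$ commutes with $\mathfrak z$, and $[\mathfrak n,\ker\alpha]\subset\sum_{\lambda\ne\alpha}\mathfrak n_\lambda$.

We have $\mathfrak a=\mathbb C\oplus V$, where $V\ne0$ is the image of $\mathfrak n_\alpha\subset\mathfrak m$. Extended by zero on $V$, the weight $\alpha$ is a $Q$-invariant functional on $\mathfrak a$. The bracket on $\mathfrak a$ is
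$$[Y,Y']=\alpha(Y)Y'-\alpha(Y')Y.\tag{7}$$

Write $\theta_{\mathfrak a}$ and $s_{\mathfrak a}$ for the projections of $\theta$ and $s$ to $\mathfrak a_E$. Then $\alpha(\theta_{\mathfrak a})=\alpha(\tau)$. This section is not identically zero, because $\alpha$ is a weight of $\mathfrak m$.

**Lemma 6.3.** *For general $x\in\Lambda$, the section $\theta_{\mathfrak a}$ of $\mathfrak a_E\otimes\sigma^*K_C$ vanishes nowhere on $\widetilde C$.*

*Proof.* Its zeros lie in the fixed finite set of zeros of $\alpha(\tau)$. It therefore suffices to show, for each $\tilde p\in\widetilde C$, that $\theta_{\mathfrak a}(\tilde p)$ does not vanish identically on $\Lambda$.

*Step 1: a local consequence of coisotropy.* Fix $x\in\Lambda$ and a coordinate $z$ at $p=\sigma(\tilde p)$. Put $\mathcal O=\mathbb C\{z\}$, with fraction field $F$. Trivialize the universal bundle holomorphically near $(x,p)$, and trivialize $K_C$ by $dz$. Then $\theta$ and its derivatives $\partial_v\theta$, for $v\in T_x\Lambda$, are elements of $\mathfrak g\otimes\mathcal O$. Define
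$$J=[\mathfrak g\otimes\mathcal O,\theta]+\sum_{v\in T_x\Lambda}\mathcal O\,\partial_v\theta,\qquad
J^\vee=\{\xi\in\mathfrak g\otimes F:\langle\xi,J\rangle\subset\mathcal O\}.$$
We claim that
$$[\theta,J^\vee]\subset J.\tag{8}$$

Let $\xi\in J^\vee$. Since $\langle[\theta,\xi],Y\rangle=\langle\xi,[Y,\theta]\rangle$ for all $Y\in\mathfrak g$, the germ $[\theta,\xi]$ is holomorphic. Let $\chi$ be a cut-off function with small support, equal to $1$ near $p$. Then
$$v_\xi=\big(\xi\,\bar\partial\chi,\ \chi[\theta,\xi]\,dz\big)$$
is smooth and satisfies the equation in (F3).

Each $v\in T_x\Lambda$ has a representative equal to $(0,\partial_v\theta\,dz)$ on the support of $\chi$. Hence
$$\Omega(v_\xi,v)=\int_C\bar\partial\chi\wedge\langle\xi,\partial_v\theta\rangle\,dz=\pm2\pi i\operatorname{Res}_p\langle\xi,\partial_v\theta\rangle\,dz=0 .$$
By coisotropy, $v_\xi$ represents some $v\in T_x\Lambda$. The two representatives of $v$ differ by a gauge variation $(\bar\partial\eta,[\theta,\eta])$, and $\eta$ is holomorphic near $p$. So $[\theta,\xi]=\partial_v\theta+[\theta,\eta]\in J$, proving (8).

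*Step 2: passing to the cover.* Let $\widetilde{\mathcal O}$ be the local ring of $\widetilde C$ at $\tilde p$, with fraction field $\widetilde F$. It is finite and free over $\mathcal O$. Expanding in a basis shows that (8) also holds for $\widetilde J=J\otimes\widetilde{\mathcal O}$ and its dual in $\mathfrak g\otimes\widetilde F$.

A holomorphic change of trivialization near $(x,\tilde p)$ alters $\partial_v\theta$ only by conjugation and by adding an element of $[\mathfrak g\otimes\widetilde{\mathcal O},\theta]$. So we may compute $\widetilde J$ in a trivialization of the $Q$-reduction. In that trivialization $\theta\in\tau+\mathfrak u$. Since $\tau$ does not depend on the point of $\Lambda$, we have $\partial_v\theta\in\mathfrak u\otimes\widetilde{\mathcal O}$.

*Step 3.* Choose $m\in\mathfrak m$ with non-zero image in $\mathfrak a$. The map $\operatorname{ad}\theta$ is generically invertible on $\mathfrak m$, so $m=[\theta,\xi]$ for some $\xi\in\mathfrak m\otimes\widetilde F$.

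This $\xi$ lies in $\widetilde J^\vee$. Indeed, $\langle\xi,\partial_v\theta\rangle=0$ because $\mathfrak m\perp\mathfrak u$, and $\langle\xi,[Y,\theta]\rangle=\langle m,Y\rangle$ is holomorphic whenever $Y$ is. So (8) gives
$$m=\sum_i c_i\,\partial_{v_i}\theta+[Y,\theta],\qquad c_i\in\widetilde{\mathcal O},\quad Y\in\mathfrak g\otimes\widetilde{\mathcal O}.\tag{9}$$
Here $[Y,\theta]$ takes values in $\mathfrak u$. By (6), $Y$ takes values in $\mathfrak q$ at general points, and hence everywhere.

Project (9) to $\mathfrak a$ and evaluate at $\tilde p$. If $\theta_{\mathfrak a}(\tilde p)$ vanished identically on $\Lambda$, every term on the right would vanish. This contradicts the choice of $m$. ∎

### 6.4. End of the proof

Choose $x$ as in Lemma 6.3. Then $\theta_{\mathfrak a}$ embeds $\sigma^*T_C$ as a holomorphic line subbundle of $\mathfrak a_E$. By (5) and (7),
$$\alpha(\tau)\,s_{\mathfrak a}=\alpha(s_{\mathfrak a})\,\theta_{\mathfrak a}.$$
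So $s_{\mathfrak a}$ lies in this line subbundle wherever $\alpha(\tau)\ne0$, and by continuity everywhere. Write $s_{\mathfrak a}=\theta_{\mathfrak a}(\beta)$, with $\beta$ a smooth section of $\sigma^*T_C$.

The first equation in (5) now gives $\bar\partial\beta=\sigma^*\mu$. Thus $\sigma^*\kappa=0$ in $H^1(\widetilde C,\sigma^*T_C)$. The trace splits $\mathcal O_C\to\sigma_*\mathcal O_{\widetilde C}$, so $\sigma^*$ is injective on $H^1(C,T_C)$. Hence $\kappa=0$.

This proves Proposition 5.1, and with it Theorems A–E. ∎
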